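\documentclass[a4paper,11pt]{article}
\usepackage[margin=23mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ithm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exm}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\vpi}{\varpi}
\newcommand{\ve}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{\underline{dim}}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
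\DeclareMathOperator{\gch}{gch}
\DeclareMathOperator{\CT}{CT}

\title{\Large\bf A Littlewood--Richardson rule of Hall type for $q$-Whittaker polynomials\\
and the positivity of their structure constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the structure constants of the Macdonald polynomials at $t=0$ (the $q$-Whittaker polynomials) of an arbitrary irreducible reduced root system.
When $1/q$ is a prime power, we express each of them as a weighted count of modules over a preprojective algebra over the field with $1/q$ elements; in particular, they are all nonnegative.
In contrast with type $A$, nonnegativity does not extend to the whole interval $0<q<1$.
In types $D$ and $E$ the largest $q<1$ at which it holds is $1/2$, and it also fails near $q=1$ in types $B_n$ ($n\ge3$), $F_4$ and $G_2$.
We deduce the existence of Hall polynomials and, in simply-laced types, that a structure constant vanishes exactly when the corresponding tensor product multiplicity does.
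The rule is an identity of inverse Chevalley type, obtained from a two-sided identity between alternating sums.
\end{abstract}

\section{Introduction}

This paper determines what the structure constants of Macdonald polynomials count at $t=0$, for all reduced root systems, and uses the answer to study their sign.

Let $\Delta$ be an irreducible reduced root system with set $P^+$ of dominant weights, and let $P_\lambda(q,t)$, $\lambda\in P^+$, be its symmetric Macdonald polynomials. Write
\begin{equation*}
P_\lambda(q,t)\,P_\mu(q,t)=\sum_{\nu\in P^+}c_{\lambda\mu}^{\nu}(q,t)\,P_\nu(q,t).
\end{equation*}
The \emph{positivity problem} asks for which $0\le q,t<1$ all the $c_{\lambda\mu}^\nu(q,t)$ are nonnegative.
In type $A$ this is conjectured for the whole square; see Stanley \cite{St} for the Jack limit, Matveev \cite{Mat}, and Mickler \cite{Mi} for recent work.
For a general root system, Yip \cite{Y} gave an alcove-walk formula whose terms have both signs.
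On the edge $q=0$ the problem is solved in all types: the constants count points in affine buildings, and they are nonnegative for $0\le t<1$ (Schwer \cite{Sc}, Ram \cite{R}).

We treat the other edge, $t=0$, and write $P_\lambda:=P_\lambda(q,0)$ and $c_{\lambda\mu}^\nu(q):=c_{\lambda\mu}^\nu(q,0)$.
We use the normalization of \cite{CF}, in which the $P_\lambda$ are level-one Demazure characters \cite{I}.
In simply-laced types they also give the graded characters of level-zero Demazure submodules \cite{NS}.
In type $A$, transposition of partitions exchanges the two edges.
Hence $c_{\lambda\mu}^\nu(q)$ is a Hall polynomial in $1/q$ up to a positive factor \cite[Chapters III and VI]{M}, and it is nonnegative for $0<q<1$ by Maley \cite{Ma}.
Other types have no such symmetry.
Besides Yip's formula, one has there the Pieri formulas of van Diejen--Emsiz \cite{DE} for small weights, and the inverse Chevalley formulas of Kouno--Naito--Orr--Sagaki \cite{KNOS}, Lenart--Naito--Orr--Sagaki \cite{LNOS} and Kouno--Naito--Orr \cite{KNO}.
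The latter lead to relations in quantum $K$-theory \cite{KN}; see also \cite{BHIKY}.
All of these formulas involve signs.
Outside type $A$ we know of no earlier result that decides, for general weights, whether the $c_{\lambda\mu}^\nu(q)$ are nonnegative, or that gives them a counting interpretation like Hall's.

Our first result is such an interpretation; the notation is explained in Section~\ref{sec:setting}.
For a finite field $\BF$, let $\Lambda$ be the preprojective algebra of $\Delta$ over $\BF$.
The multiplicities in the top and in the socle of a $\Lambda$-module $M$ are recorded by dominant weights $\tp M$ and $\soc M$.
For $\lambda,\tau\in P^+$, the symbol $[\lambda]_\tau$ denotes a $q$-falling factorial, which is positive if $\lambda-\tau\in P^+$ and zero otherwise.

\begin{ithm}[= Theorem~\ref{thm:rule} and Corollary~\ref{cor:sym}]\label{ithm:1}
Let $q=1/|\BF|$. For all $\lambda,\mu,\nu\in P^+$, with $\beta:=\lambda+\mu-\nu$, we have
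\begin{equation*}
c_{\lambda\mu}^{\nu}(q)=q^{-|\beta|^2/2}\sum_{[M]}\frac{[\lambda]_{\tp M}\,[\mu]_{\soc M}}{|\Aut M|},
\end{equation*}
where $[M]$ runs over the isomorphism classes of $\Lambda$-modules of dimension vector $\beta$.
In particular, all structure constants are nonnegative whenever $1/q$ is a prime power.
\end{ithm}

The algebra $\Lambda$ is wild except in small rank. Nevertheless, both main features of Hall's theorem survive.

\begin{ithm}[= Theorem~\ref{thm:hall}]\label{ithm:2}
The number of submodules of an injective $\Lambda$-module with given dimension vector and given top is a polynomial in $|\BF|$ with integer coefficients.
If $\Delta$ is simply-laced, then the polynomial $c_{\lambda\mu}^\nu(q)$ is nonzero if and only if $V(\nu)$ occurs in $V(\lambda)\otimes V(\mu)$.
\end{ithm}

The third result answers the positivity question for the full interval negatively in all types other than $A$ and $C$.

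\begin{ithm}[= Theorem~\ref{thm:neg}]\label{ithm:3}
The following polynomials occur as structure constants:
\begin{center}
\begin{tabular}{|c||c|c|c|}\hline
type & $D_n$ $(n\ge4)$, $E_6$, $E_7$, $E_8$ & $B_n$ $(n\ge3)$, $F_4$ & $G_2$\\ \hline
constant & $(1-q)(1-2q)$ & $(1-q^2)(1-q-q^2)$ & $(1-q^3)(1-q-q^2)$\\ \hline
\end{tabular}
\end{center}
In types $D$ and $E$, therefore, $1/2$ is the largest $q<1$ for which all structure constants are nonnegative.
\end{ithm}

Our method has a formal resemblance to that of Kouno--Naito--Orr \cite{KNO}.
To expand a scalar multiple of a Demazure character, they first prove a two-sided identity \cite[Proposition~5.1]{KNO}.
Its two sides are alternating sums over the two parts of a chain of roots, and they are compared through a signed double sum.
The desired expansion is then the unique solution of that identity.
We work with the lattice of submodules of an injective module rather than a chain of roots.
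Admissible subsets are analogous to semisimple steps in this lattice, and their statistic $\mathrm{down}$ to the dimension vector of the step.
Our two-sided identity (Proposition~\ref{prop:key}) equates the alternating sum over steps going down with the one over steps going up.
The known expansion that it is matched against is a Gaussian formula of Cherednik \cite{C,CF} rather than the Chevalley formula.
Uniqueness comes from a rigidity statement (Proposition~\ref{prop:rigid}) rather than from a triangular recursion.
Each alternating sum collapses to a nonnegative product, and this is the source of positivity.

Several ingredients come from elsewhere.
In simply-laced types, the varieties of submodules that we use are Lagrangian quiver varieties \cite{L2,ST}, and their Poincar\'e polynomials are the weight multiplicities of $P_\mu$ \cite{KoN}.
Counting irreducible components instead of points gives the geometric form of the classical Littlewood--Richardson rule, that is, the case $q=0$; see Nakajima \cite{N} and Malkin \cite{Mal}.
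Williams \cite{W} wrote the classical relativistic Toda Hamiltonians of type $A$ as generating functions of quiver Grassmannians.
The commutation of $q$-Toda Hamiltonians with a Gaussian kernel is a familiar theme; see \cite{FFJMM,DK,SS}.

We do not settle the following: the case $0<t<1$; type $C_n$ when $1/q$ is not a prime power; and, in the types of Theorem~\ref{ithm:3}, the values of $q$ not covered by Theorems~\ref{ithm:1} and~\ref{ithm:3}.

Section~\ref{sec:setting} sets up the notation for root systems and preprojective algebras, and Section~\ref{sec:whit} collects the known facts on $q$-Whittaker polynomials that we need.
The results are stated in Section~\ref{sec:results}.
The rule is proved in Section~\ref{sec:proof}, and its consequences in Section~\ref{sec:conseq}.

\section{Basic setting}\label{sec:setting}

\subsection{Root systems}
Let $\alpha_i$ and $\vpi_i$, $i\in I$, be the simple roots and fundamental weights of $\Delta$.
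Let $P$ be the weight lattice, $Q^+:=\sum_i\BZ_{\ge0}\alpha_i$, and $W$ the Weyl group.
We write $\nu\le\lambda$ if $\lambda-\nu\in Q^+$, and $V(\lambda)$ for the irreducible module of highest weight $\lambda$ over the corresponding complex simple Lie algebra.
The inner product is normalized so that $|\alpha|^2=2$ for short roots.
Put $d_i:=|\alpha_i|^2/2$, and write $\lambda=\sum_i\lambda_i\vpi_i$ for $\lambda\in P$, so that $(\lambda,\alpha_i)=d_i\lambda_i$.

For a real number $0<q<1$, set $q_\alpha:=q^{|\alpha|^2/2}$ and $q_i:=q^{d_i}$. For $\lambda,\tau\in P^+$ we define
\begin{equation*}
[\lambda]_\tau:=\prod_{i\in I}\prod_{k=0}^{\tau_i-1}(1-q_i^{\lambda_i-k}),\qquad (q)_\lambda:=[\lambda]_\lambda .
\end{equation*}
Then
\begin{equation}\label{eq:fall}
[\lambda]_\tau=\begin{cases}(q)_\lambda/(q)_{\lambda-\tau}>0&\text{if }\lambda-\tau\in P^+,\\ 0&\text{otherwise.}\end{cases}
\end{equation}

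We realize $\Delta$ by folding.
Let $\widetilde I$ be a simply-laced Dynkin diagram with simple roots $\widetilde\alpha_j$ and an automorphism $\sigma$, chosen as follows.
If $\Delta$ is simply-laced, then $\widetilde I=I$ and $\sigma=1$.
For $\Delta$ of type $B_n$, $C_n$, $F_4$, $G_2$, take $\widetilde I$ of type $A_{2n-1}$, $D_{n+1}$, $E_6$, $D_4$, with $\sigma$ of order $2,2,2,3$, respectively.
Then $I$ is the set of $\sigma$-orbits, $\alpha_i=\sum_{j\in i}\widetilde\alpha_j$, and $d_i=|i|$.
For $\lambda\in P$ and $j\in i$ we have $\lambda_i=(\lambda,\widetilde\alpha_j)$.

\subsection{Preprojective algebras}
Let $\BF$ be a finite field with $r$ elements and algebraic closure $\overline\BF$.
Take the quiver with vertex set $\widetilde I$ and one arrow $x_{jj'}\colon j'\to j$ for each ordered pair of adjacent vertices $j\sim j'$.
Let $\Pi$ be its path algebra over $\overline\BF$ modulo the relations
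\begin{equation*}
\sum_{j'\sim j}x_{jj'}x_{j'j}=0\qquad(j\in\widetilde I).
\end{equation*}
This is the preprojective algebra of $\widetilde I$; the usual signs can be removed because $\widetilde I$ is bipartite.
It is finite-dimensional, and its radical is generated by the arrows.

Let $\phi$ be the ring automorphism of $\Pi$ that acts by $a\mapsto a^r$ on $\overline\BF$ and by $\sigma$ on vertices and arrows.
We set $\Lambda:=\Pi^\phi$ (cf.\ \cite{DR}).
By Galois descent, $\Lambda\otimes_\BF\overline\BF=\Pi$, and $\Lambda$ modulo its radical is $\prod_{i\in I}\BF_i$, where $\BF_i$ is the field with $r^{d_i}$ elements.
Denote by $S_i$, $i\in I$, the simple $\Lambda$-modules.
Then $S_i\otimes\overline\BF$ is the sum of the simple $\Pi$-modules at the vertices $j\in i$.
Extension of scalars to $\overline\BF$ preserves radicals, socles and injectivity.

All modules are finite-dimensional. For a $\Lambda$-module $M$, put
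\begin{equation*}
\dv M:=\sum_i[M:S_i]\,\alpha_i,\quad
\tp M:=\sum_i[M/\mathrm{Rad}\,M:S_i]\,\vpi_i,\quad
\soc M:=\sum_i[\mathrm{Soc}\,M:S_i]\,\vpi_i .
\end{equation*}
For $\mu\in P^+$, let $E_\mu$ be the injective hull of $\bigoplus_iS_i^{\oplus\mu_i}$.
For a submodule $M\subset E_\mu$, put
\begin{equation*}
\wt M:=\mu-\dv M,\qquad d(M):=\frac{|\mu|^2-|\wt M|^2}{2}=(\mu,\dv M)-\frac{|\dv M|^2}{2}\in\BZ .
\end{equation*}

The following standard fact is the only point in the proof of the rule at which the relations of $\Pi$ are used.

\begin{lem}\label{lem:wt}
Every submodule $M\subset E_\mu$ satisfies $\soc(E_\mu/M)-\tp M=\wt M$.
\end{lem}
\begin{proof}
Extend scalars to $\overline\BF$.
Fix $j\in i$, and let $S$ be the simple $\Pi$-module at $j$, with idempotent $e_j$.
The presentation of $\Pi$ gives an exact sequence
$\Pi e_j\to\bigoplus_{j'\sim j}\Pi e_{j'}\to\Pi e_j\to S\to0$.
Applying $\Hom(-,M)$ yields the complex
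\begin{equation*}
M_j\longrightarrow\bigoplus_{j'\sim j}M_{j'}\longrightarrow M_j
\end{equation*}
formed by the outgoing and the incoming arrows at $j$.
Its homology groups are $\Hom(S,M)$, $\Ext^1(S,M)$, and the part at $j$ of the top of $M$. Hence
\begin{equation*}
\dim\Hom(S,M)-\dim\Ext^1(S,M)+(\tp M)_i=(\dv M,\widetilde\alpha_j).
\end{equation*}
Since $E_\mu$ is injective, the sequence
\begin{equation*}
0\to\Hom(S,M)\to\Hom(S,E_\mu)\to\Hom(S,E_\mu/M)\to\Ext^1(S,M)\to0
\end{equation*}
is exact. Therefore $(\soc(E_\mu/M))_i=\mu_i-\dim\Hom(S,M)+\dim\Ext^1(S,M)$.
The two equalities together give the assertion.
\end{proof}

\subsection{Steps in the lattice of submodules}
In this subsection $q=1/r$, so that $q_i^{-1}=|\BF_i|$.

\begin{defn}
A \emph{step} $M'\preceq M$ is a pair of submodules $M'\subset M\subset E_\mu$ such that $M/M'$ is semisimple (possibly zero).
If $M/M'\cong\bigoplus_iS_i^{\oplus k_i}$, we set
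\begin{equation*}
\epsilon(M',M):=\prod_{i\in I}(-1)^{k_i}q_i^{-k_i(k_i-1)/2}.
\end{equation*}
\end{defn}

This is the M\"obius function of the lattice of submodules.

\begin{lem}\label{lem:collapse}
Let $\lambda\in P^+$ and $M\subset E_\mu$. Then
\begin{align*}
\sum_{M':\,M'\preceq M}\epsilon(M',M)\,q^{(\lambda,\dv M/M')}&=[\lambda]_{\tp M},\\
\sum_{M'':\,M\preceq M''}\epsilon(M,M'')\,q^{(\lambda,\dv M''/M)}&=[\lambda]_{\soc(E_\mu/M)}.
\end{align*}
\end{lem}
\begin{proof}
Steps $M'\preceq M$ correspond to tuples of $\BF_i$-subspaces, of codimensions $k_i$, in the isotypic components of $M/\mathrm{Rad}\,M$.
Steps $M\preceq M''$ correspond to tuples of subspaces, of dimensions $k_i$, in those of $\mathrm{Soc}(E_\mu/M)$.
Both sums therefore factor over $i\in I$.
Each factor is evaluated by the $q$-binomial theorem
\begin{equation*}
\sum_{k=0}^m\binom mk_{\!x}x^{k(k-1)/2}(-z)^k=\prod_{k=0}^{m-1}(1-x^kz),
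\end{equation*}
with $x=q_i^{-1}$ and $z=q^{(\lambda,\alpha_i)}=q_i^{\lambda_i}$.
\end{proof}

\section{$q$-Whittaker polynomials}\label{sec:whit}

Fix $0<q<1$, and let $\overline{e^\kappa}:=e^{-\kappa}$ for $\kappa\in P$. Set
\begin{equation*}
\Omega:=\prod_{\alpha\in\Delta}\prod_{k\ge0}(1-q_\alpha^ke^\alpha),\qquad
\av f:=\frac{\CT(f\Omega)}{\CT(\Omega)},\qquad
\vartheta:=\sum_{\kappa\in P}q^{|\kappa|^2/2}e^\kappa,
\end{equation*}
where $\CT$ denotes the constant term, that is, the integral over the compact torus.
The formula $\av{f,g}:=\av{f\overline g}$ defines an inner product on $\BR[P]^W$.
Let $m_\lambda$ be the orbit sum of $\lambda\in P^+$.
The \emph{$q$-Whittaker polynomial} $P_\lambda$ is the element of $m_\lambda+\sum_{\nu<\lambda}\BR m_\nu$ orthogonal to all $m_\nu$ with $\nu<\lambda$.
In \cite{CF} it is called a $q$-Hermite polynomial.

We use the following known results.
Parts (1) and (2) are the limits at $t=0$ of Macdonald's norm formula and of the difference Macdonald--Mehta formula \cite{C}; see \cite[Section~1]{CF}.
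Part (3) follows from the identification with Demazure characters \cite{I}.

\begin{thm}[\cite{C,CF,I}]\label{thm:known}
Let $\lambda,\nu\in P^+$.
\begin{enumerate}
\item[\upshape(1)] $\av{P_\lambda,P_\nu}=\delta_{\lambda\nu}\,(q)_\lambda$.
\item[\upshape(2)] $\av{P_\lambda\overline{P_\nu}\,\vartheta}=q^{|\lambda-\nu|^2/2}\av\vartheta$, and $\av\vartheta=\prod_{i\in I}\prod_{k\ge1}(1-q_i^k)\ne0$.
\item[\upshape(3)] The coefficients of $P_\lambda$ are polynomials in $q$ with nonnegative integer coefficients. At $q=0$, $P_\lambda$ is the character of $V(\lambda)$.
\end{enumerate}
\end{thm}

By (3), $c_{\lambda\mu}^\nu(q)$ lies in $\BZ[q]$, and $c_{\lambda\mu}^\nu(0)$ is the multiplicity of $V(\nu)$ in $V(\lambda)\otimes V(\mu)$.
We set $c_{\lambda\mu}^\nu:=0$ for $\nu\notin P^+$.

\section{Main results}\label{sec:results}

\subsection{The Littlewood--Richardson rule}

\begin{thm}\label{thm:rule}
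Let $\BF$ be a finite field with $r$ elements, and $q=1/r$. For all $\lambda,\mu\in P^+$,
\begin{equation}\label{eq:rule}
P_\mu P_\lambda=\sum_{M\subset E_\mu}q^{d(M)}\,[\lambda]_{\tp M}\,P_{\lambda+\wt M},
\end{equation}
where the sum runs over the submodules $M$ with $\lambda-\tp M\in P^+$.
\end{thm}

For such $M$, the weight $\lambda+\wt M=(\lambda-\tp M)+\soc(E_\mu/M)$ is dominant by Lemma~\ref{lem:wt}.
Theorem~\ref{thm:rule} and the next corollary are proved in Section~\ref{sec:proof}.

\begin{cor}\label{cor:sym}
With $q=1/r$, for $\lambda,\mu\in P^+$ and $\beta=\sum_ib_i\alpha_i\in Q^+$ we have
\begin{equation}\label{eq:sym}
c_{\lambda\mu}^{\lambda+\mu-\beta}(q)
=r^{|\beta|^2/2}\sum_{[M]:\,\dv M=\beta}\frac{[\lambda]_{\tp M}[\mu]_{\soc M}}{|\Aut M|}
=\frac{r^{|\beta|^2/2}}{|G_\beta|}\sum_{M\in Z_\beta}[\lambda]_{\tp M}[\mu]_{\soc M}.
\end{equation}
Here $Z_\beta$ is the set of $\Lambda$-module structures on the $\prod_i\BF_i$-module $\bigoplus_i\BF_i^{b_i}$, and $G_\beta:=\prod_iGL_{b_i}(\BF_i)$.
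\end{cor}

In particular, at every point of the positive real torus, the numbers $c_{\lambda\mu}^\nu P_\nu/(P_\lambda P_\mu)$ are the transition probabilities $\lambda\to\nu$ of a Markov chain on $P^+$.

\begin{rem}
Suppose that $\Delta$ is simply-laced, and let $V_x^-(\lambda)$ be the level-zero Demazure submodules of \cite{KNO}, whose grading variable is the inverse of our $q$.
Then $\gch V^-_{t_\xi}(\lambda)=q^{(\lambda,\xi)}P_\lambda/(q)_\lambda$, by \cite{NS} and \cite[Proposition~3.2]{KNO}.
By \eqref{eq:fall} and Lemmas~\ref{lem:wt} and~\ref{lem:collapse}, formula \eqref{eq:rule} is equivalent to
\begin{equation*}
P_\mu\,\gch V_e^-(\lambda)=\sum_{M\preceq M''}q^{d(M)}\epsilon(M,M'')\,\gch V^-_{t_{\dv M''/M}}(\lambda+\wt M),
\end{equation*}
where the terms with $\lambda+\wt M\notin P^+$ are omitted.
The coefficients do not depend on $\lambda$, so this is an identity of inverse Chevalley type in the sense of \cite{KNO}.
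Formula \eqref{eq:rule} is its cancellation-free form.
\end{rem}

\subsection{Hall polynomials and vanishing}

\begin{thm}\label{thm:hall}
\begin{enumerate}
\item[\upshape(1)] Let $\mu,\tau\in P^+$ and $\beta\in Q^+$. There is a polynomial $g_{\mu,\beta,\tau}\in\BZ[x]$ such that, for every finite field $\BF$, the number of submodules $M\subset E_\mu$ with $\dv M=\beta$ and $\tp M=\tau$ equals $g_{\mu,\beta,\tau}(|\BF|)$.
\item[\upshape(2)] If $\Delta$ is simply-laced, then $c_{\lambda\mu}^\nu(q)\neq0$ in $\BZ[q]$ if and only if $c_{\lambda\mu}^\nu(0)\ne0$.
\end{enumerate}
\end{thm}

\subsection{Failure of positivity near $q=1$}

\begin{thm}\label{thm:neg}
There are $i\in I$ and $\nu\in P^+$ such that
\begin{equation*}
c_{\vpi_i\vpi_i}^{\nu}(q)=
\begin{cases}
(1-q)(1-2q)&\text{in types $D_n$ $(n\ge4)$, $E_6$, $E_7$, $E_8$,}\\
(1-q^2)(1-q-q^2)&\text{in types $B_n$ $(n\ge3)$, $F_4$,}\\
(1-q^3)(1-q-q^2)&\text{in type $G_2$.}
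\end{cases}
\end{equation*}
This constant is negative for $1/2<q<1$ in the first case, and for $(\sqrt5-1)/2<q<1$ in the other two.
\end{thm}

Theorems~\ref{thm:hall} and~\ref{thm:neg} are proved in Section~\ref{sec:conseq}.

\begin{rem}
Non-simply-laced root systems have a second normalization, with $q_\alpha=q$ for all $\alpha$, which belongs to the untwisted affine algebras.
Theorem~\ref{ithm:1} has no analogue there.
Consider type $C_2$, and label irreducible characters by their dimensions.
Macdonald's identity gives $\av{\chi_5}=\av{\chi_{14}}=0$, $\av{\chi_{10}}=-q$, $\av{\chi_{35}}=q^2$ and $\av{\chi_{30}}=-q^3$, where $\chi_{35}$ is the constituent of $\bigwedge^2\chi_{10}$.
Hence $\chi_5$ is a $q$-Whittaker polynomial.
We have $\chi_5^2=\chi_{14}+\chi_{10}+1$ and $\chi_5^3=\chi_{30}+2\chi_{35}+\chi_{10}+3\chi_5$.
So the coefficient of $\chi_5$ in the $q$-Whittaker expansion of $\chi_5^2$ is $\av{\chi_5^3}/\av{\chi_5^2}=-q(1-q)$, which is negative for every $0<q<1$.
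\end{rem}

\subsection{Examples}

\begin{exm}
In type $A_1$ we have $\Lambda=\BF$. Write $(q)_m:=(q)_{m\vpi_1}$.
For $\beta=k\alpha_1$ there is one module, and $r^{k^2}/|GL_k(\BF)|=1/(q)_k$.
Thus \eqref{eq:sym} becomes Rogers' linearization formula for the continuous $q$-Hermite polynomials:
\begin{equation*}
P_{m\vpi_1}P_{n\vpi_1}=\sum_{k=0}^{\min(m,n)}\frac{(q)_m(q)_n}{(q)_k(q)_{m-k}(q)_{n-k}}\,P_{(m+n-2k)\vpi_1}.
\end{equation*}
\end{exm}

\begin{exm}\label{exm:D4}
Take type $D_4$ with central node $2$, and $\lambda=\mu=\beta=\vpi_2$.
Then $\beta=\alpha_1+2\alpha_2+\alpha_3+\alpha_4$.
An element of $Z_\beta$ consists of maps $f_l\colon\BF^2\to\BF$ and $g_l\colon\BF\to\BF^2$, $l=1,3,4$, with $f_lg_l=0$ and $\sum_lg_lf_l=0$.
It contributes to \eqref{eq:sym} exactly when its top and its socle are both $S_2$.
This means that all the $f_l$ and $g_l$ are nonzero, and that there is one line $L\subset\BF^2$ with $\operatorname{im}g_l=\ker f_l=L$ for all $l$.

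There are $r+1$ choices of $L$.
The $g_lf_l$ are then three nonzero elements of $\Hom(\BF^2/L,L)\cong\BF$ with sum zero, which gives $(r-1)(r-2)$ choices.
Each of them has $r-1$ factorizations.
Since $|G_\beta|=r(r+1)(r-1)^5$ and $|\beta|^2=2$, we obtain
\begin{equation*}
c_{\vpi_2\vpi_2}^{\vpi_2}(q)=r\,(1-q)^2\,\frac{(r+1)(r-1)^4(r-2)}{r(r+1)(r-1)^5}=(1-q)(1-2q).
\end{equation*}
The factor $r-2$ counts the points of a projective line with three points removed, one for each neighbor of the central node.
\end{exm}

\section{Proof of Theorem~\ref{thm:rule}}\label{sec:proof}

\subsection{The two-sided identity}

\begin{prop}\label{prop:key}
Let $q=1/r$. For all $\lambda,\mu,\nu\in P^+$,
\begin{equation}\label{eq:key}
\sum_{M\subset E_\mu}[\lambda]_{\tp M}\,q^{(\lambda-\nu,\wt M)}
=\sum_{M\subset E_\mu}[\nu]_{\soc(E_\mu/M)}\,q^{(\lambda-\nu,\wt M)}.
\end{equation}
\end{prop}
\begin{proof}
Consider the signed double sum over all steps,
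\begin{equation*}
D:=\sum_{M'\preceq M}\epsilon(M',M)\,q^{(\lambda,\wt M')-(\nu,\wt M)}.
\end{equation*}
Since $\wt M'=\wt M+\dv M/M'$, the exponent can be written in two ways:
\begin{equation*}
(\lambda-\nu,\wt M)+(\lambda,\dv M/M')=(\lambda-\nu,\wt M')+(\nu,\dv M/M').
\end{equation*}
Use the first expression, fix $M$, and sum over the steps going down from $M$.
By Lemma~\ref{lem:collapse}, $D$ is the left-hand side of \eqref{eq:key}.
Use the second expression, fix $M'$, and sum over the steps going up from $M'$.
By the same lemma, $D$ is the right-hand side.
\end{proof}

\subsection{Rigidity}
In this subsection $q$ is any real number with $0<q<1$.
A linear endomorphism $T$ of $\BR[P]^W$ is called \emph{banded} if there is a finite set $S\subset P$ such that
\begin{equation*}
TP_\lambda=\sum_{\kappa\in S}t_\kappa(\lambda)P_{\lambda+\kappa}\qquad(\lambda\in P^+),
\end{equation*}
where $t_\kappa(\lambda)\in\BR$ is zero if $\lambda+\kappa\notin P^+$.
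By Theorem~\ref{thm:known}\,(1), such a $T$ has a banded adjoint $T^*$, given by $T^*P_\nu=\sum_{\kappa\in S}t^*_\kappa(\nu)P_{\nu-\kappa}$ with
\begin{equation}\label{eq:adj}
t^*_\kappa(\nu)=\begin{cases}t_\kappa(\nu-\kappa)\,(q)_\nu/(q)_{\nu-\kappa}&\text{if }\nu-\kappa\in P^+,\\0&\text{otherwise.}\end{cases}
\end{equation}

Let $\CC$ be the set of banded operators $T$ such that
\begin{equation*}
\av{(Tf)\,\overline g\,\vartheta}=\av{f\,\overline{(T^*g)}\,\vartheta}\qquad\text{for all }f,g\in\BR[P]^W.
\end{equation*}
Since $(T_1T_2)^*=T_2^*T_1^*$, the set $\CC$ is an algebra.
Put $f=P_\lambda$ and $g=P_\nu$, apply Theorem~\ref{thm:known}\,(2), and divide by $q^{|\lambda-\nu|^2/2}\av\vartheta$.
We find that a banded operator $T$ lies in $\CC$ if and only if
\begin{equation}\label{eq:crit}
\sum_{\kappa\in S}t_\kappa(\lambda)\,q^{|\kappa|^2/2+(\lambda-\nu,\kappa)}
=\sum_{\kappa\in S}t^*_\kappa(\nu)\,q^{|\kappa|^2/2+(\lambda-\nu,\kappa)}
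\qquad\text{for all }\lambda,\nu\in P^+.
\end{equation}

\begin{lem}\label{lem:mult}
Multiplication by any $h\in\BR[P]^W$ belongs to $\CC$.
\end{lem}
\begin{proof}
Its adjoint is multiplication by $\overline h$, so we only have to show that it is banded.
Suppose that $P_\nu$ occurs in $hP_\lambda$.
Then $\nu\le\lambda+\kappa$ for some $\kappa$ in the support of $h$.
By adjointness, $P_\lambda$ occurs in $\overline hP_\nu$, so $\lambda\le\nu-\kappa'$ for some $\kappa'$ in the support of $h$.
Thus $\kappa'\le\nu-\lambda\le\kappa$, which confines $\nu-\lambda$ to a finite set.
\end{proof}

We call $\lambda^0\in P^+$ \emph{generic} for $T$ if $\lambda^0_i>0$ for all $i$ and the function $(\lambda^0,\cdot)$ is injective on the finite set $S-S$.
Any finite collection of banded operators has a common generic weight.

\begin{lem}\label{lem:limit}
Let $T\in\CC$, and let $\lambda^0$ be generic for $T$.
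For $\kappa\in S$ and $\eta\in P$, the limit
\begin{equation*}
\bar t_\kappa:=\lim_{N\to\infty}t_\kappa(N\lambda^0+\eta)
\end{equation*}
exists and does not depend on $\eta$.
If $\bar t_\kappa=0$ for all $\kappa$, then $T=0$.
\end{lem}
\begin{proof}
Let $K(\lambda,\nu)$ be the common value of the two sides of \eqref{eq:crit}.
As a function of $\nu$, it is a linear combination of the functions $q^{-(\nu,\kappa)}$, $\kappa\in S$, by the left-hand side.
As a function of $\lambda$, it is a linear combination of the functions $q^{(\lambda,\kappa')}$, $\kappa'\in S$, by the right-hand side.
Each of these two families consists of distinct characters of the monoid $P^+$, and hence is linearly independent.
It follows that
\begin{equation*}
K(\lambda,\nu)=\sum_{\kappa,\kappa'\in S}m(\kappa,\kappa')\,q^{-(\nu,\kappa)+(\lambda,\kappa')}
\end{equation*}
for some constants $m(\kappa,\kappa')$, which we extend by zero to $P\times P$.
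Comparing coefficients with the two sides of \eqref{eq:crit} gives
\begin{equation}\label{eq:sep}
t_\kappa(\lambda)=q^{-|\kappa|^2/2}\sum_{\gamma}m(\kappa,\kappa+\gamma)\,q^{(\lambda,\gamma)},\qquad
t^*_\kappa(\nu)=q^{-|\kappa|^2/2}\sum_{\gamma}m(\kappa-\gamma,\kappa)\,q^{(\nu,\gamma)}.
\end{equation}

We may assume that $T\neq0$, so that $m\ne0$.
Among those $\gamma$ for which the set $S_\gamma:=\{\kappa\mid m(\kappa,\kappa+\gamma)\ne0\}$ is nonempty, let $\gamma_0$ be the one with $(\lambda^0,\gamma_0)$ minimal.
It is unique because $\lambda^0$ is generic.
Take $\lambda=N\lambda^0$ with $N$ large. By \eqref{eq:adj},
\begin{equation*}
t^*_\kappa(\lambda+\kappa)=t_\kappa(\lambda)\,(q)_{\lambda+\kappa}/(q)_\lambda ,
\end{equation*}
and $(q)_{\lambda+\kappa}/(q)_\lambda\to1$ as $N\to\infty$.
Substitute \eqref{eq:sep}, divide by $q^{(\lambda,\gamma_0)}$, and let $N\to\infty$. This yields
\begin{equation*}
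q^{(\kappa,\gamma_0)}\,m(\kappa-\gamma_0,\kappa)=m(\kappa,\kappa+\gamma_0)\qquad(\kappa\in S).
\end{equation*}
So the nonempty finite set $S_{\gamma_0}$ is stable under translation by $-\gamma_0$, which forces $\gamma_0=0$.
Consequently, every $\gamma\ne0$ that occurs in \eqref{eq:sep} has $(\lambda^0,\gamma)>0$.
The limit therefore exists and equals $q^{-|\kappa|^2/2}m(\kappa,\kappa)$, and it is nonzero for $\kappa\in S_0\ne\emptyset$.
\end{proof}

\begin{prop}\label{prop:rigid}
Every $T\in\CC$ is multiplication by $T(1)$.
\end{prop}
\begin{proof}
Let $T,U\in\CC$ have coefficients $t_\kappa$ and $u_\kappa$, and choose $\lambda^0$ generic for $T$, $U$ and $TU-UT$.
The coefficient of $P_{\lambda+\kappa}$ in $TUP_\lambda$ is
$\sum_{\kappa_1+\kappa_2=\kappa}t_{\kappa_1}(\lambda+\kappa_2)\,u_{\kappa_2}(\lambda)$.
By Lemma~\ref{lem:limit}, along $\lambda=N\lambda^0$ it tends to $\sum_{\kappa_1+\kappa_2=\kappa}\bar t_{\kappa_1}\bar u_{\kappa_2}$.
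This limit is symmetric in $T$ and $U$.
Hence all the limits attached to $TU-UT\in\CC$ vanish, and Lemma~\ref{lem:limit} gives $TU=UT$.

By Lemma~\ref{lem:mult}, we may take $U$ to be multiplication by $h\in\BR[P]^W$. Then $T(h)=TU(1)=UT(1)=h\,T(1)$.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:rule}]
Fix $\mu$, and define $TP_\lambda$ to be the right-hand side of \eqref{eq:rule}.
The module $E_\mu$ is finite, so $T$ is banded, with
\begin{equation*}
t_\kappa(\lambda)=q^{(|\mu|^2-|\kappa|^2)/2}\sum_{M:\,\wt M=\kappa}[\lambda]_{\tp M}.
\end{equation*}
If $\wt M=\kappa$, then Lemma~\ref{lem:wt} gives $\nu-\kappa-\tp M=\nu-\soc(E_\mu/M)$.
If this weight is dominant, then so is $\nu-\kappa$.
Hence \eqref{eq:fall} and \eqref{eq:adj} give
\begin{equation*}
t^*_\kappa(\nu)=q^{(|\mu|^2-|\kappa|^2)/2}\sum_{M:\,\wt M=\kappa}[\nu]_{\soc(E_\mu/M)}
\qquad\text{for all }\nu\in P^+.
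\end{equation*}
With these coefficients, \eqref{eq:crit} is \eqref{eq:key} multiplied by $q^{|\mu|^2/2}$. Therefore $T\in\CC$.

By Proposition~\ref{prop:rigid}, $T$ is multiplication by $T(1)=TP_0$.
A nonzero module has nonzero top, so only $M=0$ contributes to $TP_0$.
Thus $T(1)=P_\mu$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sym}]
Let $\dv M=\beta$. Then $|\Hom(M,E_\mu)|=\prod_i|\BF_i|^{\mu_ib_i}=r^{(\mu,\beta)}$.
The restriction map
\begin{equation*}
\Hom(M,E_\mu)\to\Hom(\mathrm{Soc}\,M,\mathrm{Soc}\,E_\mu)
\end{equation*}
is linear and surjective, and a homomorphism is injective if and only if its restriction is.
The proportion of injective maps in the target is $[\mu]_{\soc M}$.
Hence $E_\mu$ has exactly $r^{(\mu,\beta)}[\mu]_{\soc M}/|\Aut M|$ submodules isomorphic to $M$.
Substituting this in \eqref{eq:rule} gives the first equality in \eqref{eq:sym}.
The second is the orbit--stabilizer formula for the action of $G_\beta$ on $Z_\beta$.
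\end{proof}

\section{Proofs of Theorems~\ref{thm:hall} and \ref{thm:neg}}\label{sec:conseq}

\subsection{Hall polynomials and vanishing}

\begin{proof}[Proof of Theorem~\ref{thm:hall}]
(1) Fix $\mu$ and $\beta$, put $d:=(\mu,\beta)-|\beta|^2/2$, and let $n_\tau$ be the number of submodules in question.
Theorem~\ref{thm:rule} with $\lambda=\tau$ gives
\begin{equation*}
(q)_\tau\,n_\tau=q^{-d}\,c_{\tau\mu}^{\tau+\mu-\beta}(q)-\sum_{\tau'}[\tau]_{\tau'}\,n_{\tau'},
\end{equation*}
where $\tau'\in P^+$ runs over the weights with $\tau-\tau'\in P^+\setminus\{0\}$.
By induction on $\sum_i\tau_i$, we get $n_\tau=A(r)/B(r)$ for all prime powers $r$, where $A,B\in\BZ[x]$ do not depend on $r$ and $B$ is monic.
Write $A=gB+C$ with $g,C\in\BZ[x]$ and $\deg C<\deg B$.
The integers $C(r)/B(r)$ tend to $0$ as $r\to\infty$, so $C=0$.

(2) Suppose that $c_{\lambda\mu}^\nu\ne0$ in $\BZ[q]$, and put $\beta:=\lambda+\mu-\nu$.
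Choose a prime power $r$ with $c_{\lambda\mu}^\nu(1/r)\ne0$.
Regard $Z_\beta$ and $G_\beta$ as varieties over $\BF$.
Let $X_\beta$ be the space of representations of dimension $\beta$ of an oriented Dynkin quiver of type $\Delta$, so that $\dim G_\beta-\dim X_\beta=|\beta|^2/2$.

By Gabriel's theorem, $X_\beta$ has finitely many orbits over $\overline\BF$.
The fiber of $Z_\beta\to X_\beta$ over a representation $x$ is the vector space $\Ext^1(x,x)^*$, whose dimension is the codimension of the orbit of $x$.
So the preimage of each orbit is irreducible of dimension $\dim X_\beta$, and $Z_\beta$ is of pure dimension $\dim X_\beta$ (cf.\ \cite{L1}).

The conditions $\lambda-\tp M\in P^+$ and $\mu-\soc M\in P^+$ define an open subset $Y\subset Z_\beta$.
It is nonempty by \eqref{eq:sym}, so $\dim Y=\dim X_\beta$.
By the Lang--Weil estimate, $|Y(\BF_{r^m})|\ge\frac12r^{m\dim X_\beta}$ for infinitely many $m$.
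We also have $|G_\beta(\BF_{r^m})|\le r^{m\dim G_\beta}$.
For these $m$, formula \eqref{eq:sym} over $\BF_{r^m}$ gives
\begin{equation*}
c_{\lambda\mu}^\nu(r^{-m})\ge\frac12\prod_{k\ge1}(1-r^{-mk})^{2|I|}.
\end{equation*}
Letting $m\to\infty$, we obtain $c_{\lambda\mu}^\nu(0)>0$. The converse is trivial.
\end{proof}

\subsection{Negative structure constants}
For $\kappa\in P$, put $\kappa^-:=\sum_i\max(0,-\kappa_i)\,\vpi_i$.

\begin{lem}\label{lem:ext}
Let $\lambda,\mu\in P^+$ and $\kappa\in P$.
If $\kappa$ is not a weight of $V(\mu)$, then $c_{\lambda\mu}^{\lambda+\kappa}=0$.
If $\kappa\in W\mu$, then $c_{\lambda\mu}^{\lambda+\kappa}=[\lambda]_{\kappa^-}$.
\end{lem}
\begin{proof}
Both sides are polynomials in $q$, so we may take $q=1/r$.
Let $\Sigma$ be the set of weights of submodules of $E_\mu$, and let $M$ have weight $\kappa$.
Put $a:=(\tp M)_i$ and $b:=(\soc(E_\mu/M))_i$.
Removing or adding copies of $S_i$ shows that $\kappa+k\alpha_i\in\Sigma$ for $-b\le k\le a$.
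Since $b-a=\kappa_i$ by Lemma~\ref{lem:wt}, we have $s_i\kappa\in\Sigma$.
Thus $\Sigma$ is $W$-stable and contained in $\mu-Q^+$, so it consists of weights of $V(\mu)$.
This gives the first assertion.

Now let $\kappa\in W\mu$, so that $\kappa\in\Sigma$.
The weights $\kappa\pm\alpha_i$ cannot both be weights of $V(\mu)$, so $ab=0$.
Hence $\tp M=\kappa^-$. Also $d(M)=0$.
It remains to show that $M$ is unique, which we do by induction on the height of $\mu-\kappa$.
For $\kappa=\mu$ we have $M=0$.
Otherwise choose $i$ with $\kappa_i<0$, and remove the $S_i$-part of the top of $M$.
The result $M'$ has weight $s_i\kappa$, so it is unique.
The $S_i$-part of $\mathrm{Soc}(E_\mu/M')$ has length $(s_i\kappa)_i=-\kappa_i$, and therefore equals $M/M'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:neg}]
If $\beta$ is supported on $J\subset I$, then the right-hand side of \eqref{eq:sym} involves only the preprojective algebra of $J$ and the coordinates $\lambda_i,\mu_i$ with $i\in J$.
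The diagrams $D_n$ and $E_n$ contain $D_4$, and the diagrams $B_n$ and $F_4$ contain $B_3$, with the same $d_i$.
It therefore suffices to treat $D_4$, $B_3$ and $G_2$, and to prove the formulas for $q=1/r$.
Type $D_4$ is Example~\ref{exm:D4}.

In the other two cases, let $\xi$ be the highest short root and $\eta$ the highest root.
Both are fundamental weights, and we compute $x:=c_{\eta\eta}^\eta$.
The weights of $V(\xi)$ are $0$ and the elements of $W\xi$.
Since $-1\in W$, we have $\overline{P_\lambda}=P_\lambda$. Hence $\av{P_\xi P_\eta,P_\xi P_\eta}=\av{P_\xi^2,P_\eta^2}$, that is,
\begin{equation}\label{eq:pars}
\sum_\nu(c_{\xi\eta}^\nu)^2\,(q)_\nu=\sum_\nu c_{\xi\xi}^\nu\,c_{\eta\eta}^\nu\,(q)_\nu .
\end{equation}

\emph{Type $B_3$.}
Here $\xi=\vpi_1=\alpha_1+\alpha_2+\alpha_3$, $\eta=\vpi_2$, $q_1=q_2=u:=q^2$ and $q_3=q$.
We claim that $c_{\lambda\xi}^\lambda=0$ whenever $\lambda_3=0$.
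Let $M$ satisfy $\dv M=\soc M=\xi$.
Over $\overline\BF$ it is a module of type $A_5$ with dimension vector $(1,1,1,1,1)$.
The relations imply that at most one of the two maps along each edge is nonzero.
The middle vertex does not lie in the socle, so one of the two maps leaving it is nonzero.
By $\phi$-symmetry, both are.
Hence both maps entering it vanish, and $S_3$ occurs in the top of $M$.
The claim now follows from \eqref{eq:sym}.

Together with Lemma~\ref{lem:ext}, the claim gives
\begin{align*}
P_\xi^2&=P_{2\xi}+(1-u)P_\eta+(1-u),\\
P_\xi P_\eta&=P_{\xi+\eta}+(1-u)P_{2\vpi_3}+(1-u)P_\xi .
\end{align*}
The same lemma gives $c_{\eta\eta}^{2\xi}=c_{\eta\eta}^0=1-u$, because $2\xi-\eta=\alpha_1$ and $-\eta$ lie in $W\eta$.
So \eqref{eq:pars} reads
\begin{equation*}
(1-u)^2+(1-u)^3(1-q)+(1-u)^3=(1-u)^3(1+u)+(1-u)^2x+(1-u)^2,
\end{equation*}
and $x=(1-q^2)(1-q-q^2)$.

\emph{Type $G_2$.}
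Let $\alpha_1$ be the short simple root.
Then $\xi=\vpi_1=2\alpha_1+\alpha_2$, $\eta=\vpi_2=3\alpha_1+2\alpha_2$, $q_1=q$ and $q_2=v:=q^3$.
An element of $Z_\beta$ is a pair of $\BF_2$-linear maps
\begin{equation*}
f\colon\BF^{b_1}\otimes\BF_2\to\BF_2^{b_2},\qquad g\colon\BF_2^{b_2}\to\BF^{b_1}\otimes\BF_2
\end{equation*}
such that $fg=0$ and the three Galois conjugates of $gf$ have sum zero.
(Recall that $\BF_2$ is the field of order $r^3$ attached to the node $2$.)

First, $c_{\eta\xi}^\eta=0$.
Indeed, if $\dv M=\xi$ and $\tp M=\eta$, then $f=0$, so the socle contains $S_1^{\oplus2}$ and $[\xi]_{\soc M}=0$.
It follows that $c_{\eta\eta}^\xi\,(q)_\xi=\av{P_\xi P_\eta^2}=0$. By Lemma~\ref{lem:ext},
\begin{align*}
P_\xi^2&=P_{2\xi}+(1-q)P_\eta+c_{\xi\xi}^\xi P_\xi+(1-q),\\
P_\xi P_\eta&=P_{\xi+\eta}+(1-v)P_{2\xi}+(1-v)P_\xi,
\end{align*}
and $c_{\eta\eta}^0=1-v$.

Next we compute $c_{\eta\eta}^{2\xi}$ from \eqref{eq:sym}.
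Here $\beta=2\alpha_1+2\alpha_2$ and $|\beta|^2/2=4$.
The top and the socle are both $S_2$ exactly when $f$ and $g$ have rank one and the line $L:=\ker f=\operatorname{im}g$ is not defined over $\BF$.
In that case the three conjugates of $L$ are distinct.
Nonzero nilpotent $2\times2$ matrices with three distinct kernels are linearly independent.
So the remaining relation is equivalent to $gf=0$, that is, to $\operatorname{im}f=\ker g$.
There are $r^3-r$ choices of $L$, then $r^3+1$ choices of $\operatorname{im}f$, and then $(r^3-1)^2$ choices of $(f,g)$.
Since $|G_\beta|=(r^3-r)(r-1)\cdot r^3(r^3+1)(r^3-1)^2$, we get
\begin{equation*}
c_{\eta\eta}^{2\xi}=\frac{r^4(1-v)^2}{r^3(r-1)}=\frac{(1-v)^2}{1-q}.
\end{equation*}
Now \eqref{eq:pars} reads
\begin{equation*}
(1-q)(1-v)+(1-v)^2(1-q)(2-q^2)=(1-v)^2(1-q^2)+(1-q)(1-v)\,x+(1-q)(1-v),
\end{equation*}
and $x=(1-q^3)(1-q-q^2)$.
\end{proof}

\end{document}
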